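\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks, citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Link}{{\rm Link}}
\newcommand{\Supp}{{\rm Supp}}
\newcommand{\sm}{{\rm sm}}
\newcommand{\dbar}{\bar\partial}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}
\numberwithin{equation}{section}

\begin{document}
\title{A direct proof of finiteness of local fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tian and Xu reduced the finiteness of the local fundamental group of a klt singularity to a finiteness statement for log Fano pairs of smaller dimension. We obtain their conclusion directly from H\"ormander's $L^2$ estimate, without their hypothesis, stratification theory or the minimal model program. Taking cones, we also recover Braun's theorem that the smooth locus of a log Fano pair has finite orbifold fundamental group.
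\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\C$. This note is about two groups: the fundamental group of the link of a klt singularity, and that of the smooth locus of a log Fano pair. Tian and Xu \cite{TX17} studied them through the two statements below. Both are now theorems of Braun \cite{Bra21}, but we keep their original names.

\begin{conj}[Global Finiteness]\label{conj-g}
Suppose that $(X,D)$ is a projective klt pair with $-(K_X+D)$ ample and $D=\sum(1-\frac1{m_i})D_i$, where $m_i\in\mathbb{Z}_{>0}$. If $X^0\subset X$ is an open set on which $(X,\Supp D)$ is simple normal crossing and whose complement has codimension at least two, then the orbifold fundamental group $\pi_1(X^0,D|_{X^0})$ is finite.
\end{conj}

\begin{conj}[Local Finiteness]\label{conj-l}
For every point $x$ of a klt pair $(X,\Delta)$ of dimension at least two, the group $\pi_1(\Link(x\in X))$ is finite.
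\end{conj}

The local statement is due to Koll\'ar \cite[8.24]{Kol13}. Xu \cite{Xu14} proved both for the profinite completions, by an induction that alternates between them. The main theorem of \cite{TX17} is one step of this induction for the topological groups.

\begin{thm}[Tian--Xu]\label{thm-TX}
Conjecture \ref{conj-g} in dimensions $\le n-1$ implies Conjecture \ref{conj-l} in dimension $n$.
\end{thm}

Their proof extracts a Koll\'ar component by means of \cite{BCHM10}, and analyzes the retraction of a neighborhood onto it, one Whitney stratum at a time, using stratified Morse theory. Braun adapted this analysis to the smooth locus of the germ. He then closed the induction by extending Takayama's method \cite{Tak00}, based on the $\Gamma$-reduction, to orbifolds.

We prove Theorem \ref{thm-TX} by establishing its conclusion outright, in the stronger form \cite[Theorem 1]{Bra21}. The group in the statement is defined in Section \ref{ss-groups}.

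\begin{thm}\label{thm-main}
Let $x$ be a point of a klt pair $(X,\Delta)$, and let $D\le\Delta$ be a divisor with coefficients of the form $1-\frac1m$, $m\in\mathbb{Z}_{>0}$. Let $U$ be the intersection of $X$ with a small ball centered at $x$. Then $\pi_1(U^{\sm},D)$ is finite. In particular, Conjecture \ref{conj-l} holds in every dimension.
\end{thm}

Here is the idea. By Noether normalization, a dense open subset $Z$ of the universal cover is a covering of the complement of a hypersurface $\{h=0\}$ in a ball of $\C^n$. The $L^2$ holomorphic functions on $Z$ that vanish to order $N$ at a point $z$ form a subspace of codimension at most $N^n$. By linear algebra, the Bergman function of this subspace is bounded below by a constant times $|h|^{2n}$, except at $N^n$ or fewer points of each fiber. The exponent $2n$ does not depend on $N$. So for large $N$, the $n/N$-th power of this function is a weight that is singular enough at $z$, while the klt condition absorbs its zeros along $h=0$. H\"ormander's estimate then gives a holomorphic function on $Z$ with value $1$ at $z$ and with $L^2$ norm bounded \emph{independently of $z$}. We let the image of $z$ tend to $x$, and a normal family argument shows that $Z$ has finitely many sheets.

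Besides H\"ormander's estimate and elementary function theory, we use only a log resolution, to express the klt condition as the convergence of an integral, and the local conic structure, which is already needed to define the link.

The global statement follows by passing to a cone.

\begin{cor}\label{cor-global}
Conjecture \ref{conj-g} holds in every dimension.
\end{cor}

Theorem \ref{thm-main} and Corollary \ref{cor-global} contain the two applications given in \cite{TX17}, to klt threefold singularities and to Fano threefolds with canonical singularities.

We close the introduction by comparing with other approaches and recording what we borrow.

\begin{rem}
Global finiteness has recently been reproved using free curves of higher genus \cite{JLR25, LT26}, and the smooth locus of a klt Fano variety has been shown to be rationally connected \cite{XuZ26}. To pass from such results to local finiteness one still needs Theorem \ref{thm-TX} or Braun's version of it. An unpublished metric approach of Fu and Song, mentioned in \cite{FGSW26}, also keeps the inductive scheme of \cite{TX17}.

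The use of singular weights on an infinite cover to study klt pairs is due to Takayama \cite{Tak00, Tak03}, who applied it to fundamental groups of resolutions. Separating the sheets of a covering by $L^2$ sections, and comparing with a finite dimensional space of jets, is an idea of Napier and Ramachandran \cite{NR98}. The infinite product in Section \ref{ss-count} is a multiplicative form of the Poincar\'e series of Gromov \cite{Gro91}, which are also used in \cite{Tak00, TX17, Bra21}. Lemma \ref{l-ext} is a standard kind of extension result, see \cite[VIII.7]{Dem12}. What we believe to be new is the weight of Lemma \ref{l-weight}, the uniform bound it gives in Proposition \ref{p-peak}, and the deduction of finiteness from that bound.
\end{rem}

\begin{convention}
Our terminology for pairs is that of \cite{KM98}. In a pair $(X,\Delta)$, the variety $X$ is normal and $\Delta$ is an effective $\mathbb{Q}$-divisor. Coverings are unramified and may be infinite. A function or measure and its pullback to a covering are denoted by the same letter. We write $\lambda$ for Lebesgue measure, $\Omega$ for the open unit ball of $\C^n$, and ``psh'' for plurisubharmonic and not identically $-\infty$.
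\end{convention}

\section{Preliminary}

\subsection{Orbifold fundamental groups}\label{ss-groups}

Let $\Delta_i$ be the components of $\Delta$, and let $D=\sum(1-\frac1{m_i})\Delta_i\le\Delta$. For a connected Euclidean open set $U\subset X$ put
$$U^*=U^{\sm}\setminus\Supp\Delta .$$
The group $\pi_1(U^{\sm},D)$ is the quotient of $\pi_1(U^*)$ by the normal subgroup generated by the elements $\gamma^{m_i}$, where $\gamma$ is a small loop around $\Delta_i$ at a point of $U$ where $X$ and $\Supp\Delta$ are smooth. For $D=0$ it is $\pi_1(U^{\sm})$. Removing an analytic subset of codimension at least two from a manifold does not change its fundamental group. Hence the group in Conjecture \ref{conj-g} is $\pi_1(X^{\sm},D)$.

Embed a neighborhood of $x\in X$ in an affine space, and let $U_s$ be its intersection with the open ball of radius $s$ about $x$. By the local conic structure of semialgebraic sets \cite[Section 9.3]{BCR98}, there is $s_0>0$ such that, for $0<s\le s_0$, the set $U_s$ is connected, the inclusion $U_s^*\subset U_{s_0}^*$ is a homotopy equivalence, and $U_s\setminus\{x\}$ is homotopy equivalent to $\Link(x\in X)$. A small ball in Theorem \ref{thm-main} means one of radius at most $s_0$.

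We will use the Riemann extension theorems on a normal complex space \cite[Chapter 7]{GR84}. A holomorphic function extends across a nowhere dense analytic subset if it is locally bounded near that subset, or if the subset has codimension at least two. In particular, a nowhere dense analytic subset does not disconnect a connected normal space.

\subsection{$L^2$ estimates}

In this subsection $Z$ is a connected Stein manifold with a local biholomorphism $p\colon Z\to\Omega$. For a K\"ahler form $\omega$ and a $(0,1)$-form $\alpha$, let $|\alpha|^2_\omega$ be the least $a\ge0$ with $i\bar\alpha\wedge\alpha\le a\omega$.

\begin{thm}[{\cite{Hor65}, \cite[Th\'eor\`eme 5.1]{Dem82}}]\label{thm-H}
Let $\omega$ be a K\"ahler form on $Z$, not necessarily complete, and let $\Phi$ be psh with $i\partial\dbar\Phi\ge\omega$. For every smooth $\dbar$-closed $(0,1)$-form $\alpha$ there is a function $v$ with $\dbar v=\alpha$ and
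$$\int_Z|v|^2e^{-\Phi}d\lambda\le\int_Z|\alpha|_\omega^2e^{-\Phi}d\lambda,$$
provided that the right hand side is finite.
\end{thm}

This is the usual estimate for $(n,1)$-forms, with $K_Z$ trivialized by $dp_1\wedge\dots\wedge dp_n$. We apply it only through the following lemma.

\begin{lem}\label{l-ext}
Let $c>0$, and let $\varphi$ and $\rho\ge0$ be smooth functions on $Z$ such that $\varphi$ and $\log\rho$ are psh. Let $g$ be holomorphic on $\{\rho<1\}$, with
$$I:=\int_{\{\rho<1\}}|g|^2e^{-\varphi}d\lambda<\infty.$$
Then there is $f\in\cO(Z)$ that agrees with $g$ at every point where $\rho^{-c}$ is not locally integrable, and satisfies
$$\int_Z\frac{|f|^2}{(1+\rho)^{2c}}\,e^{-\varphi}d\lambda\le CI.$$
The constant $C$ depends only on $c$.
\end{lem}

\begin{proof}
Put
$$\psi=|p|^2+c\log(1+\rho),\qquad \omega=i\partial\dbar\psi,\qquad \Phi=\varphi+\psi+c\log\rho .$$
The function $t\mapsto\log(1+e^t)$ is increasing, with second derivative $e^t/(1+e^t)^2$. Composing it with $\log\rho$, we see that $\omega$ is a K\"ahler form, and that
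\begin{equation}\label{e-omega}
\omega\ge c\,\frac{i\partial\rho\wedge\dbar\rho}{\rho(1+\rho)^2}\qquad\text{where }\rho>0 .
\end{equation}
Also $i\partial\dbar\Phi\ge\omega$.

Fix a smooth function $\chi\colon\mathbb{R}\to[0,1]$ equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Then $u=\chi(\rho)g$, extended by zero, is smooth on $Z$, and $\dbar u=\chi'(\rho)g\,\dbar\rho$ is supported in $\{\frac14\le\rho\le\frac12\}$. On this set $e^{-\Phi}\le4^ce^{-\varphi}$, and $|\dbar\rho|^2_\omega\le2/c$ by \eqref{e-omega}. So Theorem \ref{thm-H} gives $v$ with $\dbar v=\dbar u$ and $\int_Z|v|^2e^{-\Phi}d\lambda\le C'I$, where $C'$ depends only on $c$.

The function $f=u-v$ is holomorphic. It satisfies the required estimate, because $\int_Z|u|^2e^{-\varphi}d\lambda\le I$ and $e^{-\Phi}\ge e^{-1}(1+\rho)^{-2c}e^{-\varphi}$. Finally, $v=u-f$ is continuous and $|v|^2\rho^{-c}$ is locally integrable. Hence $v$ vanishes at every point where $\rho^{-c}$ is not locally integrable. At such a point $\rho=0$, so $f=u=g$.
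\end{proof}

\section{Local fundamental group}

\subsection{Coverings of a hypersurface complement}\label{ss-weight}

Let $h$ be a nonzero polynomial on $\C^n$, scaled so that
\begin{equation}\label{e-h}
|h(y)|\le1\quad\text{and}\quad|h(y)-h(y')|\le|y-y'|\qquad\text{for }y,y'\in\Omega .
\end{equation}
Put $\Omega^0=\Omega\setminus\{h=0\}$ and let $p\colon Z\to\Omega^0$ be any connected covering. As $\Omega^0$ is Stein, so is $Z$ \cite{Ste56}. Put $Z'=p^{-1}(\frac12\Omega)$.

\begin{lem}\label{l-weight}
Let $N$ be a positive integer. For every $z\in Z$ there is a smooth function $\rho\ge0$ on $Z$, with $\log\rho$ psh, such that
\begin{enumerate}
\item $\rho=O(|p-p(z)|^{2N})$ near $z$;
\item every fiber of $p$ contains at most $N^n$ points where $\rho<1$;
\item $1+\rho\le C|h|^{-4n}$ on $Z'$, where $C$ depends only on $n$ and $N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H$ be the Hilbert space of holomorphic functions on $Z$ with $\|f\|^2=\int_Z|f|^2d\lambda<\infty$. We first separate the sheets.

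\smallskip
\noindent\emph{Claim.} There is $A>0$, depending only on $n$, with the following property. For every $y\in\Omega^0$ and $w\in p^{-1}(y)$, some $f_w\in H$ equals $1$ at $w$, vanishes on the rest of $p^{-1}(y)$, and has $\|f_w\|\le A|h(y)|^{-n}$.
\smallskip

Indeed, let $\delta=|h(y)|\le 1$. By \eqref{e-h}, the convex set $\{y'\in\Omega:|y'-y|<\delta\}$ lies in $\Omega^0$, so $p$ is trivial over it. Let $g$ be $1$ on the sheet through $w$ and $0$ on the other sheets. Apply Lemma \ref{l-ext} with $c=n$, $\varphi=0$, and $\rho_0=|p-y|^2/\delta^2$ in the role of $\rho$. The function $\rho_0^{-n}$ is not locally integrable at any point of $p^{-1}(y)$, so the resulting function $f_w$ has the required values. Since $I\le\lambda(\Omega)\delta^{2n}$ and $1+\rho_0\le5\delta^{-2}$, we get $\|f_w\|^2\le A^2\delta^{-2n}$. This proves the claim.

Let $W\subset H$ be the closed subspace of functions vanishing to order at least $N$ at $z$. Its codimension is at most $r:=N^n$. It is nonzero, as it contains $(p_1-p_1(z))^Nf_z$. Consider its Bergman function
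$$\beta(w)=\sup\{|f(w)|^2: f\in W,\ \|f\|\le1\}=\sum_k|s_k(w)|^2,$$
where $(s_k)$ is an orthonormal basis of $W$. As usual, $\beta$ is smooth and $\log\beta$ is psh. We set
$$\rho=(r+1)^2A^2\,|h|^{-2n}\beta .$$
Since $h$ has no zeros on $Z$, the function $\rho$ is smooth and $\log\rho$ is psh.

The functions in the unit ball of $W$ are uniformly bounded near $z$, so (1) follows from the Schwarz lemma.

For (2), let $w_0,\dots,w_r$ be distinct points of a fiber $p^{-1}(y)$. Since $W$ has codimension at most $r$, it contains a combination $f=\sum a_kf_{w_k}$ with $\max|a_k|=1$. Then $\|f\|\le(r+1)A|h(y)|^{-n}$, while $|f(w_k)|=|a_k|=1$ for some $k$. For this $k$ we have $\rho(w_k)\ge1$.

For (3), let $w\in Z'$. By \eqref{e-h}, the ball of radius $|h(w)|/2$ about $p(w)$ lies in $\Omega^0$, so it lifts to a ball about $w$. The mean value inequality on this ball gives $\beta(w)\le4^n\lambda(\Omega)^{-1}|h(w)|^{-2n}$. As $|h|\le1$, (3) follows.
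\end{proof}

\subsection{Functions on the universal cover}\label{ss-cover}

We now take up the situation of Theorem \ref{thm-main}. Let $n=\dim X\ge1$ and $G=\pi_1(U^{\sm},D)$. After shrinking $X$ and $U$, we may assume that $X$ is affine and that $\cO_X(\ell(K_X+\Delta))$ is free, with generator $\sigma$, for some positive integer $\ell$ such that $\ell\Delta$ is integral.

By Noether normalization there is a finite surjective morphism $\nu\colon X\to\C^n$ with $\nu(x)=0$. Let $V$ be the connected component of $\nu^{-1}(\Omega)$ containing $x$. Multiplying $\nu$ by a large constant, we arrange that $V$ is relatively compact in $U$. Choose a nonzero polynomial $h$ that satisfies \eqref{e-h} and vanishes on the branch locus of $\nu$ and on $\nu({\rm Sing}\,X\cup\Supp\Delta)$. Put
$$V^0=V\cap\nu^{-1}(\Omega^0)\subset U^*,\qquad V'=V\cap\nu^{-1}(\tfrac12\Omega).$$
Then $V^0$ is connected, and is a finite covering of $\Omega^0$.

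Let $\widetilde U\to U^*$ be the connected Galois covering defined by $\pi_1(U^*)\to G$, and let $q\colon Z\to V^0$ be its restriction to $V^0$. By Section \ref{ss-groups}, $\widetilde U$ is connected over each $U_s^*\subset U^*$, and this remains true when the zero set of $h\circ\nu$ is removed. That is,
\begin{equation}\label{e-conn}
Z_s:=q^{-1}(U_s\cap V^0)\ \text{ is connected whenever }U_s\subset V.
\end{equation}
Every component of $Z$ maps onto $V^0$, and so meets $Z_s$. Thus $Z$ is connected, and Section \ref{ss-weight} applies to the covering $p=\nu\circ q\colon Z\to\Omega^0$. Note that $Z'=q^{-1}(V'\cap V^0)$.

On $V^0$ write $\sigma=\tau\cdot(d\nu_1\wedge\dots\wedge d\nu_n)^{\otimes\ell}$, where $\tau$ is holomorphic and nowhere zero. The measure defined by $\sigma$ is
$$\mu=|\sigma|^{2/\ell}=|\tau|^{2/\ell}\lambda .$$
On a log resolution of $(X,\Delta+{\rm div}(h\circ\nu))$, the function $h$ is locally a unit times a monomial in suitable coordinates $t_i$, and $\mu$ is a smooth volume form times $\prod|t_i|^{2b_i}$, where the $b_i$ are discrepancies of $(X,\Delta)$. As the pair is klt, $b_i>-1$. Since $V$ is relatively compact, we can therefore fix $\epsilon>0$ with
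\begin{equation}\label{e-klt}
\int_{V^0}|h|^{-\epsilon}d\mu<\infty .
\end{equation}

\begin{prop}\label{p-peak}
There is a constant $M$ such that for every $z\in Z$ there is $f\in\cO(Z)$ with
$$f(z)=1\qquad\text{and}\qquad\int_{Z'}|f|^2d\mu\le M .$$
\end{prop}

\begin{proof}
Fix an integer $N\ge8n^2/\epsilon$ and put $c=n/N$. The function $\varphi=\epsilon\log|h|-\frac2\ell\log|\tau|$ is pluriharmonic on $Z$, and $e^{-\varphi}\lambda=|h|^{-\epsilon}\mu$. Given $z$, take $\rho$ from Lemma \ref{l-weight}, and apply Lemma \ref{l-ext} to $g=1$. This is possible because, by Lemma \ref{l-weight}(2) and \eqref{e-klt},
$$I=\int_{\{\rho<1\}}|h|^{-\epsilon}d\mu\le N^n\int_{V^0}|h|^{-\epsilon}d\mu<\infty .$$
Since $cN=n$, Lemma \ref{l-weight}(1) shows that $\rho^{-c}$ is not locally integrable at $z$. So the function $f$ we obtain has $f(z)=1$. Since $8nc\le\epsilon$, Lemma \ref{l-weight}(3) gives $(1+\rho)^{2c}\le C_1|h|^{-\epsilon}$ on $Z'$. Therefore
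$$\int_{Z'}|f|^2d\mu\le C_1\int_Z\frac{|f|^2}{(1+\rho)^{2c}}\,|h|^{-\epsilon}d\mu\le C_2\int_{V^0}|h|^{-\epsilon}d\mu,$$
where $C_1$ and $C_2$ depend only on $n$ and $N$.
\end{proof}

\subsection{Counting the sheets}\label{ss-count}

Let $T\subset V'$ be the complement of the singular loci of $X$ and of $\Supp\Delta$. Since $X$ is normal, $V'\setminus T$ is an analytic subset of codimension at least two. The next lemma is where the condition $D\le\Delta$ is used.

\begin{lem}\label{l-fiber}
Every point of $T$ has a neighborhood $Q$ and a constant $C$ such that
$$\sum_{w\in q^{-1}(u)}|f(w)|^2\le C\int_{Z'}|f|^2d\mu$$
for all $u\in Q\cap V^0$ and all $f\in\cO(Z)$.
\end{lem}

\begin{proof}
We may assume that the integral is finite. Choose a small coordinate polydisc $\mathbb{D}^n\Subset T$ centered at the point, on which $\Delta=a\{t_1=0\}$ and $D=(1-\frac1m)\{t_1=0\}$. Here $a=0$ and $m=1$ if the point is not on $\Supp\Delta$. Define $\kappa\colon\mathbb{D}^n\to\mathbb{D}^n$ by $\kappa(\zeta)=(\zeta_1^m,\zeta_2,\dots,\zeta_n)$. Up to a factor bounded above and below by positive constants, $\kappa^*\mu$ equals $|\zeta_1|^{2(m-1-ma)}\lambda$. As $a\ge1-\frac1m$, the exponent is at most $0$, so $\lambda\le C'\kappa^*\mu$ for some constant $C'$.

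By the definition of $G$, the covering $\widetilde U\to U^*$ becomes trivial after pullback by $\kappa$. So $\kappa$ has lifts $\kappa_\gamma\colon\kappa^{-1}(V^0)\to Z'$, indexed by $\gamma\in G$, whose values at $\zeta$ enumerate the fiber $q^{-1}(\kappa(\zeta))$. As $\kappa$ has degree $m$,
$$\sum_{\gamma\in G}\int_{\kappa^{-1}(V^0)}|f\circ\kappa_\gamma|^2d\lambda\le C'm\int_{Z'}|f|^2d\mu .$$
The set $\kappa^{-1}(V^0)$ is the complement of a hypersurface in $\mathbb{D}^n$, and a square integrable holomorphic function extends across a hypersurface. So each $f\circ\kappa_\gamma$ extends to $\mathbb{D}^n$. Applying the mean value inequality to each of them and summing over $\gamma$, we get the assertion for $Q=\kappa(\frac12\mathbb{D}^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Choose points $z_j\in Z$ with $q(z_j)\to x$. By Proposition \ref{p-peak}, there are $f_j\in\cO(Z)$ with $f_j(z_j)=1$ and $\int_{Z'}|f_j|^2d\mu\le M$. For $u\in V'\cap V^0$ and $t\in\C$, put
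$$S_j(u)=\sum_{w\in q^{-1}(u)}|f_j(w)|^2,\qquad P_j(u,t)=\prod_{w\in q^{-1}(u)}\bigl(1-tf_j(w)^2\bigr).$$
The mean value inequality, applied on each sheet, shows that the series converges locally uniformly on $V'\cap V^0$. Hence $P_j$ is holomorphic, and $|P_j(u,t)|\le e^{|t|S_j(u)}$.

By Lemma \ref{l-fiber}, the $P_j$ are bounded near each point of $T\times\C$, uniformly in $j$. By the Riemann extension theorems they extend holomorphically to $T\times\C$, and then to $V'\times\C$. By Montel's theorem we may pass to a subsequence that converges in $\cO(T\times\C)$. The restriction map
$$\cO(V'\times\C)\to\cO(T\times\C)$$
is a continuous linear bijection of Fr\'echet spaces, so its inverse is continuous. Thus the $P_j$ converge locally uniformly on all of $V'\times\C$ to a holomorphic function $P$.

The entire function $P(x,\cdot)$ takes the value $1$ at $0$. So there is $R>1$ such that it has no zero on the circle $|t|=R$. By locally uniform convergence, there is $s>0$ such that $U_s\subset V'$ and, for all large $j$, the function $P_j$ has no zero on $U_s\times\{|t|=R\}$. Fix such a $j$ with $q(z_j)\in U_s$.

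The function $|f_j|^2$ does not take the value $1/R$ on $Z_s$. Indeed, if it did so at $w$, then $P_j$ would vanish at $(q(w),f_j(w)^{-2})$. But $Z_s$ is connected by \eqref{e-conn}, and $|f_j(z_j)|^2=1>1/R$. Therefore $|f_j|^2>1/R$ everywhere on $Z_s$. For any $u\in U_s\cap V^0$ we conclude that
$$|G|=\#\,q^{-1}(u)\le R\,S_j(u)<\infty .$$

It remains to treat the link. Let $n\ge2$ and take $D=0$, so that the group $\pi_1(U^{\sm}\setminus\{x\})=\pi_1(U^{\sm})$ is finite. The universal cover of $U\setminus\{x\}$ is a connected normal space, so its smooth locus is connected. This means that
$$\pi_1(U^{\sm}\setminus\{x\})\to\pi_1(U\setminus\{x\})=\pi_1(\Link(x\in X))$$
is surjective. Hence the last group is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-TX}]
By Theorem \ref{thm-main}, the conclusion holds with no assumption on log Fano pairs.
\end{proof}

\section{Finiteness of $\pi_1(X^{\sm},D)$ for a log Fano pair $(X,D)$}

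\begin{proof}[Proof of Corollary \ref{cor-global}]
We may assume that $\dim X\ge1$. For $k$ sufficiently large and divisible, $-k(K_X+D)$ is very ample and gives a projectively normal embedding of $X$. Let $Y$ be the affine cone over this embedding, $o$ its vertex, and $D_Y$ the cone over $D$. The cone over a klt pair is klt when the polarization is a positive multiple of the anti-log-canonical divisor \cite[Lemma 3.1]{Kol13}. So $(Y,D_Y)$ is klt.

Let $U$ be the intersection of $Y$ with a small ball about $o$. As $\dim Y\ge2$, we have $\pi_1(U^*)=\pi_1(U^*\setminus\{o\})$. The projection
$$U^*\setminus\{o\}\to X^{\sm}\setminus\Supp D$$
is a bundle of punctured discs, so it is surjective on fundamental groups. It sends a small loop around a component of $D_Y$ to a small loop around the corresponding component of $D$. Hence it induces a surjection
$$\pi_1(U^{\sm},D_Y)\to\pi_1(X^{\sm},D)=\pi_1(X^0,D|_{X^0}).$$
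The group on the left is finite by Theorem \ref{thm-main}.
\end{proof}

\end{document}
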